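\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\p{\partial}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\la{\lambda}
\def\La{\Lambda}
\def\dl{\delta}
\def\R{\mathbb R}
\def\B{\mathbb B}
\def\E{\mathcal E}
\def\N{\mathcal N}
\def\dv{\operatorname{div}}
\def\df{\operatorname{def}}

\begin{document}
\title{\bf Formation of dense singularities for multidimensional scalar conservation laws with smooth initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the entropy solution of $\p_tu+\dv F(u)=0$ with smooth initial data after its shocks have formed and interacted. In every space dimension $d\ge3$ we construct an open set of smooth fluxes and smooth data for which the solution is locally Lipschitz but nowhere $C^1$ in an open region of space-time. The same solution has a noncharacteristic shock surface which separates two smooth states and is nowhere $C^1$. Thus the singular support has interior points, and no small perturbation of the flux or of the data removes them. The open set contains polynomial fluxes and analytic data, and the result applies to the multidimensional Burgers equation in high dimension. The singularities are produced by a single collision of four regular shocks.
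\end{abstract}

\begin{quote}{\bf Keywords:} Scalar conservation law, multidimensional shock wave, generic regularity, singular support, shock interaction.\end{quote}
\begin{quote}{\bf Mathematics Subject Classification 2020:} 35L65, 35L67, 35B65\end{quote}

\section{Introduction}

\subsection{The problem and the main result}

Consider the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{array}{l}
\p_tu+\dv_{\mathbf x}F(u)=0,\qquad (t,\mathbf x)\in\R_+\times\R^d,\\
u(0,\mathbf x)=u_0(\mathbf x),
\end{array}\right.
\end{equation}
where $F$ is smooth and $u_0$ is smooth and bounded. It has a unique global entropy solution \cite{Kr}, whose gradient in general blows up in finite time. Under a generic nondegeneracy condition, Yin and Zhu \cite{YZ} showed that near the first blowup point the solution has a single regular shock surface and is $C^1$ off that surface. We ask how much of this picture survives at later times.

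For $d=1$ and uniformly convex $F$ the answer is classical. For every smooth datum the solution is smooth off a closed null set \cite{Da1}, and for generic data this set is a locally finite union of curves \cite{Sch}. A very weak multidimensional version of these two statements is the following partial regularity property.

\smallskip
{\bf For a dense set of smooth data, $u$ is $C^1$ on a dense open subset of $\R_+\times\R^d$.\hfill (PR)}
\smallskip

We show that (PR) is false for $d\ge3$, even if the flux may be perturbed too.

\begin{theorem}\label{main}
Let $d\ge3$ and $T>2$. There are a polynomial flux $F^0$, a function $u_0^0\in C_c^\infty(\R^d)$, an integer $N$ and $\dl>0$ with the following property. If $F$ and $u_0$ are smooth and
\begin{equation}\label{open}
\|F-F^0\|_{C^N([-5,5])}+\|u_0-u_0^0\|_{C^N(\R^d)}<\dl,
\end{equation}
then the entropy solution $u$ of \eqref{eq} satisfies:

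\noindent(1) There is an open set $\Omega\subset\R_+\times\R^d$ in which $u$ is locally Lipschitz, whose sections $\Omega_t$ are nonempty for $2\le t\le T$, and such that the points where $u(t,\cdot)$ is not differentiable are dense in every section $\Omega_t$. In particular $u$ is not $C^1$ on any open subset of $\Omega$.

\noindent(2) There is a Lipschitz shock surface $\Sigma$, on the two sides of which $u$ agrees with two $C^\infty$ solutions and on which the Lax inequalities are strict, such that the points where $\Sigma$ has no tangent hyperplane are dense in $\Sigma$.
\end{theorem}

\begin{corollary}\label{cor}
There is $d_0$ such that, for $d\ge d_0$, conclusions (1) and (2) hold for the Burgers equation $\p_tu+\sum_{j=1}^du^j\p_{x_j}u=0$ and a nonempty $C^N$-open set of smooth data.
\end{corollary}

\subsection{Remarks and outline of the proof}

\begin{remark}
The set \eqref{open} contains real analytic data, for instance convolutions of $u_0^0$ with narrow Gaussians. Hence a polynomial flux and analytic data need not give a piecewise analytic, or even subanalytic, solution. By \cite{Sch}, nothing of this kind is stable for a uniformly convex flux in one dimension.
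\end{remark}

\begin{remark}
For nondegenerate fluxes, the jump set of a bounded entropy solution is rectifiable \cite{DOW}, and the solution is continuous off it \cite{Si}. Corollary \ref{cor} shows that smoothness of the data does not improve these conclusions to $C^1$ regularity on a dense open subset, either of the jump set or of its complement.
\end{remark}

\begin{remark}
The singularities that are dense in $\Omega$ are singularities of $\nabla u$. We do not claim that shocks are dense. Our construction needs two variables along an interaction edge, so it does not apply to $d=2$, and we do not decide (PR) in that case.
\end{remark}

We recall some related work. The birth of one shock in several dimensions is studied in \cite{Na} and \cite{YZ}. Generic regularity in one dimension without convexity is treated in \cite{Da2}. Two-dimensional interactions and Riemann problems are studied in \cite{Gu}, \cite{Li} and \cite{ZZ}; in particular \cite{Li} discusses the breakdown of piecewise smoothness for discontinuous data. Serre \cite{Se} describes the Lipschitz fronts that can separate two constant states, whose roughness is already present in the data. The closest result in spirit is that of Caravenna and Spinolo \cite{CS}. For a one-dimensional $3\times3$ system they use repeated reflections to obtain infinitely many shocks from an open set of smooth data.

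The proof is built on the pattern of Figure 1, which is a two-dimensional section of the solution. Four shocks $I,J,I',J'$ arrive from the left. The edge $V$ sends two shocks $A,A'$ backward, and each returns to $V$ around a triangle. Hence the position of $V$ at a point $Z$ depends on its position at two earlier points $T_1Z$ and $T_2Z$. Where the lower triangle degenerates, the edge has a corner. The two loops copy this corner infinitely often, and the copies cannot cancel because they are all convex. They are dense in a sector, by the covering argument familiar from overlapping iterated function systems. A rarefaction fan centered on $V$ then spreads them over an open set. Finally, the comparison principle shows that the pattern really occurs in the entropy solution.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.85,>=stealth]
\foreach \s in {1,-1}{
\draw[->,thick] (0,0)--(-4,-2*\s);
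\draw[->,thick] (-4,-2*\s)--(-1.33,-1.33*\s);
\draw[->,thick] (-1.33,-1.33*\s)--(-0.05,-0.05*\s);
\draw[->,thick] (-6.5,-2.37*\s)--(-4.05,-2.01*\s);
\draw[->,thick] (-2.1,-2.87*\s)--(-1.35,-1.37*\s);}
\foreach \k in {-0.4,-0.2,0,0.2,0.4}{\draw (0,0)--(-6.5,\k);}
\draw[dashed] (0,-2.8)--(0,2.8);
\node[right] at (0,0) {$V$};
\node at (-2.4,-0.9) {$A$};\node at (-2.4,0.9) {$A'$};
\node at (-2.6,-1.95) {$B$};\node at (-2.6,1.95) {$B'$};
\node at (-0.5,-0.95) {$C$};\node at (-0.5,0.95) {$C'$};
\node at (-5.4,-2.5) {$J$};\node at (-5.4,2.5) {$J'$};
\node at (-1.55,-2.4) {$I$};\node at (-1.55,2.4) {$I'$};
\node[below] at (-4,-2.05) {$Q_1$};\node[right] at (-1.33,-1.5) {$Q_2$};
\node[left] at (-6.5,0) {fan};
\end{tikzpicture}

{\bf Figure 1. A section of the shock pattern, not to scale. Arrows point forward in time.}
\end{figure}

In Section 2 we choose the flux and construct the pattern. In Section 3 we prove that its corners are dense. In Section 4 we produce it from smooth data and prove Theorem \ref{main}. The formation of a single shock is treated in the Appendix.

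\section{Construction of the shock surfaces}

Write $\mathbf x=(x,y,z,z'')$ with $z''\in\R^{d-3}$, and replace $(t,z)$ by $\la=(\la_1,\la_2)$, where
$$t=\la_1-3\la_2,\qquad z=\la_2 .$$
Put $Z=(\la,z'')\in\R^{d-1}$, and regard vectors of $\R^2$ as vectors with $z''=0$. A \emph{slice} is an $(x,y)$-plane $Z=\mathrm{const}$. In the variables $(x,y,Z)$ the equation reads $\dv\Phi(u)=0$. We shall take $F^0=(f,g,h,0,\dots,0)$, for which
$$\Phi^0=(f,g,H),\qquad H(v)=(v+3h(v),h(v)).$$

There are five lower types of shock, with end states $i_b<j_b$, slopes $s_b$ and offsets $\gamma_b$:
$$
\begin{array}{c|ccccc}
b&I&J&A&B&C\\ \hline
(i_b,j_b)&(-4,-3)&(-3,-1)&(-2,-1)&(-3,-2)&(-4,-2)\\
s_b&13&4&7&5&9\\
\gamma_b&4&-6&0&-4&0
\end{array}
$$
The mirror type $b'$ has end states $(-j_b,-i_b)$ and slope $-s_b$. We call $I,J,I',J'$ the \emph{inputs}.

\begin{lemma}\label{flux}
There are polynomials $f$ (odd), $g$ (even) and $h$, independent of $d$ and linearly independent modulo affine functions, with the following properties.

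\noindent(a) At $v=-4,-3,-2,-1$ the pair $(f,g)$ equals $(-19,-216)$, $(-7,-60)$, $(5,0)$, $(1,-28)$. At $v=-3,-2,-1$ the pair $(f',g')$ equals $(12,72)$, $(0,0)$, $(12,24)$.

\noindent(b) For each type $b$, the function $P_b=(g-s_bf)-(g-s_bf)(i_b)$ vanishes at $j_b$ and is positive on $(i_b,j_b)$. Its zeros at the end states are simple, except at $\pm2$, where $P_b''>0$. For the inputs, $P_b''<0$ on $[i_b,j_b]$.

\noindent(c) For $i=\pm3,\pm4$, we have $f'(i)>0$ and $(f(v)-f(i))(v-i)>0$ on $[-5,5]\setminus\{i\}$.

\noindent(d) $f'(0)=-1$, $g''(0)=2$, $g>g(0)$ on $[-1,1]\setminus\{0\}$, and $g-f>(g-f)(-1)$ on $(-1,0]$.

\noindent(e) $H(i)=iw_1$ for $i=-4,\dots,-1$ and $H(i)=iw_2$ for $i=1,\dots,4$, where $w_1=\frac17(1,-2)$ and $w_2=(4,1)$. Moreover $H'(-2)=(-2,-1)$ and $H'(2)=-\frac15(1,2)$.
\end{lemma}

\begin{proof}
We first define smooth $f,g$ on $[-5,0]$ and extend them by parity. On $[-3,-1]$ put
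$$r=v+2,\qquad q=4r^2(4-r-2r^2),\qquad f=5-q,\qquad g=-12r^2-4q .$$
Then $0\le q<12$ for $-1<r\le1$, and
$$P_J=12(1-r^2),\quad P_A=12r^2(1-r)(3+2r),\quad P_B=4r^2(1+r)(1-2r),\quad P_C=P_B+4q .$$
At $v=-3$ we have $f'>0$, $P_I'<0$ and $P_I''<0$. So we can continue $f$ and $P_I$ to $[-5,-3]$ with $f'>0$, $P_I''<0$, $f(-4)=-19$ and $P_I(-4)=0$. On that interval $P_C=P_I+4(f+19)$.

Continue $g$ and $g-f$ to $[-1,0]$ so that $f=-v$ and $g=-\frac{57}2+v^2$ near $0$, with $-\frac{57}2<g<-27$ on $[-1,0)$ and $-29<g-f<-27$ on $(-1,0]$. Then $|f|\le2$ there, and (a)--(d) hold.

These properties persist under $C^2$-small changes which keep the $2$-jets at the integers. Hence $f$ and $g$ can be taken to be polynomials of the same parity. Finally (e) is an interpolation condition on $h$, and we choose $h$ of degree larger than those of $f$ and $g$.
\end{proof}

Define the linear functions $X^0=\frac23(\la_1+\la_2)$, $Y^0=16(\la_1-\la_2)$ and, for the lower types $b$,
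\begin{equation}\label{pb}
p_b=Y^0-s_bX^0+\gamma_b\la_1,\qquad p_{b'}=Y^0+s_bX^0-\gamma_b\la_2 .
\end{equation}
The \emph{model lines} in the slice $Z$ are $y=s_bx+\ve p_b(Z)$. The lines $A,C,A',C'$ pass through $\ve(X^0,Y^0)$. Relative to this point, $A,J,B$ meet at $\ve\la_1(-2,-14)$ and $B,I,C$ meet at $\ve\la_1(-1,-9)$.

Two small constants $k_0$ and $\omega_0$ will be fixed below, and $\ve$ is then taken much smaller than both. In Sections 2 and 3, the positive constants $M$, $c$ and those in $O(\cdot)$ depend only on $F^0$, $d$ and $T$. Fix a large ball $\B\subset\R^{d+1}$ about the origin. It is to contain the backward cones of dependence, down to $t=-2$, of all points within distance $1$ of $\{\tau(\Phi^0)'(k):0\le\tau\le T,\ |k|\le1\}$, for all fluxes near $F^0$.

\emph{Data of size} $\dl_1\le\ve^3$ consist of a smooth flux $F$, smooth solutions $u_i$ of $\dv\Phi(u)=0$ on $2\B$ for $i=\pm1,\dots,\pm4$, and a function $\vp_b\in C^1(\R^{d-1})$ for each input, such that
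$$\|F-F^0\|_{C^2([-5,5])},\quad\|u_i-i\|_{C^1},\quad\|\vp_b-\ve p_b\|_{C^1}\ \le\ \dl_1 .$$
Let $E_b$ be the field $\Phi(u_{j_b})-\Phi(u_{i_b})$, normalized to have $x$-component $1$. The Rankine--Hugoniot condition says that a shock of type $b$ is tangent to $E_b$. By Lemma \ref{flux}, $E_b$ is $O(\dl_1)$-close in $C^1$ to a constant field $(1,s_b,\sigma_b)$, and
\begin{equation}\label{sig}
\sigma_A=-\tfrac14w_1,\quad\sigma_B=\sigma_C=\tfrac1{12}w_1,\qquad \sigma_{A'}=-\tfrac14w_2,\quad\sigma_{B'}=\sigma_{C'}=\tfrac1{12}w_2 .
\end{equation}
Using a fixed cutoff, we change $E_b$ outside $\B$ so that it equals this constant outside $2\B$. For $|k|\le k_0$ we add a type $R_k$. Its field is the constant vector $\Phi'(k)$, normalized in the same way, and its slope is $-2k+O(k^3+\dl_1)$.

Let $(0,y_b(P),Z_b(P))$ be the point where the trajectory of $E_b$ through $P$ meets $x=0$. Up to errors $O(\dl_1)$ in $C^1(\R^{d+1})$ we have $y_b=y-s_bx$ and $Z_b=Z-\sigma_bx$. For $\vp$ with Lipschitz constant $O(\ve)$, the \emph{$b$-front with trace $\vp$} is the set $\{y_b=\vp(Z_b)\}$. It is a Lipschitz graph $y=G_b(x,Z)$ tangent to $E_b$, and almost everywhere
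\begin{equation}\label{graph}
\p_xG_b=s_b+O(\ve),\qquad\nabla_ZG_b=\nabla\vp(Z_b)+O(\dl_1).
\end{equation}

A vector $p$ is a \emph{subgradient} of $\vp$ at $\zeta$ if $\vp(\zeta+e)\ge\vp(\zeta)+p\cdot e-o(|e|)$. We say that $\vp$ has a \emph{corner} at $\zeta$ if it has two different subgradients there; it is then not differentiable at $\zeta$. The number
$$\df\vp(\zeta)=\min_p\ \limsup_{e\to0}\frac{(\vp(\zeta)+p\cdot e-\vp(\zeta+e))^+}{|e|}$$
vanishes exactly when a subgradient exists.

\begin{lemma}\label{edge}
Let $a,b,o$ be types with $s_o=\theta s_a+(1-\theta)s_b$, where $|s_a-s_b|\ge1$ and $\frac19\le\theta\le\frac89$. Take an $a$-front with trace $\vp$ and a $b$-front with trace $\psi$. Their intersection contains exactly one point $P(\zeta)$ with $Z_o=\zeta$, and the trajectories of $E_o$ through it form an $o$-front, with trace $\E_o(\vp,\psi)$. Put $\alpha=Z_a\circ P$ and $\beta=Z_b\circ P$.

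\noindent(1) The maps $\alpha-\mathrm{id}$ and $\beta-\mathrm{id}$ have Lipschitz constant $O(\ve)$ and size $O(|\vp|+|\psi|+\dl_1)$. Moreover
$$\E_o(\vp,\psi)=\theta\,\vp\circ\alpha+(1-\theta)\,\psi\circ\beta+O(\dl_1)\quad\text{in }W^{1,\infty}.$$

\noindent(2) For a second pair $\tilde\vp,\tilde\psi$, put $\Delta_a=(\tilde\vp-\vp)\circ\alpha$ and $\Delta_b=(\tilde\psi-\psi)\circ\beta$. Then, pointwise,
$$\E_o(\tilde\vp,\tilde\psi)-\E_o(\vp,\psi)=\theta\Delta_a+(1-\theta)\Delta_b+O(\ve)(|\Delta_a|+|\Delta_b|).$$

\noindent(3) $\df\E_o(\vp,\psi)\le(\theta+O(\ve))(\df\vp)\circ\alpha+(1-\theta+O(\ve))(\df\psi)\circ\beta$. Subgradients $p$ of $\vp$ at $\alpha(\zeta)$ and $q$ of $\psi$ at $\beta(\zeta)$ give a subgradient $\theta p+(1-\theta)q+O(\ve^2)$ at $\zeta$. If one of $\vp,\psi$ has a corner there and the other a subgradient, then $\E_o(\vp,\psi)$ has a corner at $\zeta$.
\end{lemma}

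\begin{proof}
Use $(x,y_o,Z_o)$ as coordinates. Up to errors $O(\dl_1)$ in $C^1$, we have $Z_a=Z_o-(\sigma_a-\sigma_o)x$, and likewise for $Z_b$. The two fronts are given by
$$y_o-(s_a-s_o)x=\vp(Z_a)+O(\dl_1),\qquad y_o-(s_b-s_o)x=\psi(Z_b)+O(\dl_1).$$
The left sides are independent linear forms in $(x,y_o)$. The right sides have Lipschitz constant $O(\ve)$ in all variables. So for $Z_o=\zeta$ there is a unique solution $(x,y_o)$, and it is $O(\ve)$-Lipschitz in $\zeta$. Adding the equations with weights $\theta$ and $1-\theta$ eliminates $x$, which gives (1). Subtracting the systems for two pairs gives (2).

For (3), let $\vp_0,\psi_0$ be affine functions which agree with $\vp,\psi$ at $\alpha(\zeta),\beta(\zeta)$ and whose gradients attain the minima in the definition of $\df$. These gradients are $O(\ve)$. By the implicit function theorem $\E_o(\vp_0,\psi_0)$ is $C^1$, and it agrees with $\E_o(\vp,\psi)$ at $\zeta$. Now (2) gives the inequality, and (1) gives the formula for the subgradient. If $p$ is replaced by $\tilde p\ne p$, then by (2) the $C^1$ function changes at $\zeta+e$ by $(\theta+O(\ve))(\tilde p-p)\cdot(\alpha(\zeta+e)-\alpha(\zeta))$. This is not $o(|e|)$, so the two subgradients obtained are different.
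\end{proof}

The remaining six traces are defined by
\begin{equation}\label{net}
\begin{aligned}
&\vp_B=\E_B(\vp_A,\vp_J),&&\vp_C=\E_C(\vp_B,\vp_I),&&\vp_A=\min\{\E_A(\vp_C,\vp_{C'}),\E_A(\vp_C,\vp_{J'})\},\\
&\vp_{B'}=\E_{B'}(\vp_{A'},\vp_{J'}),&&\vp_{C'}=\E_{C'}(\vp_{B'},\vp_{I'}),&&\vp_{A'}=\max\{\E_{A'}(\vp_{C'},\vp_C),\E_{A'}(\vp_{C'},\vp_J)\}.
\end{aligned}
\end{equation}
In each row the successive weights $\theta$ are $\frac13,\frac12,\frac89,\frac{11}{13}$. The last column says that $A$ issues from the intersection of $C$ with the graph of $\min(G_{C'},G_{J'})$, and $A'$ from the intersection of $C'$ with the graph of $\max(G_C,G_J)$.

\begin{lemma}\label{exist}
System \eqref{net} has a unique solution with Lipschitz constants $O(\ve)$ and $\vp_b(0)=O(\dl_1)$. For $e\in\R^2$ with $\max(|e_1|,|e_2|)=1$, put $\mu_b=\|\ve^{-1}\p_e\vp_b-p_b(e)\|_\infty$. Then $\mu_C,\mu_{C'}<\frac15$. If $|e_2|\le\frac12$, then $\mu_A,\mu_B<\frac23$. If $|e_1|\le\frac12$, then $\mu_{A'},\mu_{B'}<\frac23$.
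\end{lemma}

\begin{proof}
Regard \eqref{net} as a fixed point problem for $(\vp_A,\vp_{A'})$. The trace $\vp_A$ enters $\vp_C$ with weight $\frac16$. By Lemma \ref{edge}(1), the conditions $\operatorname{Lip}\vp\le M\ve$, $|\vp(0)|\le M\dl_1$ are preserved if $M$ is large and $\ve$ is small. By Lemma \ref{edge}(2), the map contracts by the factor $\frac16+O(\ve)$ in the norm $\sup|\vp|/(1+|\zeta|)$.

The $p_b$ satisfy each relation in \eqref{net} with $\E$ replaced by the weighted mean, except that the second entries of the minimum and the maximum give $p_A+\frac{12}{13}\la_2$ and $p_{A'}-\frac{12}{13}\la_1$. Hence, by Lemma \ref{edge}(1) and up to errors $O(\ve)$,
$$\mu_B\le\tfrac13\mu_A,\qquad\mu_C\le\tfrac16\mu_A,\qquad\mu_A\le\tfrac16\max(\mu_A,\mu_{A'})+\tfrac{12}{13}|e_2| .$$
The mirror inequalities hold with $e_1$ in place of $e_2$. So $\max(\mu_A,\mu_{A'})\le\frac{72}{65}+O(\ve)$, and $\mu_A\le\frac{42}{65}+O(\ve)$ when $|e_2|\le\frac12$. The claims follow.
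\end{proof}

In the slice $Z$, let $V(Z)=(X(Z),Y(Z))$ be the point where the graphs of $\max(G_C,G_J)$ and $\min(G_{C'},G_{J'})$ cross. Put
$$\La_1=\tfrac16(G_C-G_J)(X,Z),\qquad\La_2=\tfrac16(G_{J'}-G_{C'})(X,Z).$$
These functions of $Z$ have Lipschitz constant $O(\ve)$.

Let $V_1$ be the crossing of $C$ with $\min(G_{C'},G_{J'})$, and let $Q_1=A\cap J$ and $Q_2=B\cap I$. The pairs $V_1Q_1$, $Q_1Q_2$, $Q_2V_1$ lie on $A$, $B$, $C$ respectively. By \eqref{graph} there is a real number $l$ with
\begin{equation}\label{tri}
Q_1-V_1=l\big((-2,-14)+O(\ve)\big),\qquad Q_2-V_1=l\big((-1,-9)+O(\ve)\big).
\end{equation}
At the abscissa of $V_1$ we then have $G_C-G_J=(6+O(\ve))l$ and $G_I-G_C=(4+O(\ve))l$. There are two cases.
\begin{itemize}
\item If $l\ge0$, then $V=V_1$, $\La_1=(1+O(\ve))l$, and $G_J\le G_C=Y\le G_I$ at $x=X$.
\item If $l<0$, then $V$ lies above and to the left of $V_1$, $\La_1<0$, and $G_I,G_C<G_J=Y$ at $x=X$.
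\end{itemize}
In both cases
\begin{equation}\label{clip}
Y=\max\{G_J,\min(G_C,G_I)\}\quad\text{at }x=X .
\end{equation}
On $x<X$ consider the curves
$$\Gamma_1=\min(G_I,G_C)\ \le\ \Gamma_2=\max(G_J,G_B,G_C)\ \le\ \Gamma_3=\max(G_J,G_A).$$
If $\La_1>0$ they form the lower half of Figure 1. If $\La_1\le0$ they reduce to $I,J,J$. The mirror statements hold for $\La_2$ and the upper curves $\Gamma_3'\le\Gamma_2'\le\Gamma_1'$.

Let $m_b(Z)$ be the height of the front $b$ above the point $J\cap J'$ of the slice. Define $\ell(Z)=(\ell_1,\ell_2)$ by
\begin{equation}\label{ell}
m_I=\tfrac\ve4(67\ell_1+27\ell_2),\qquad m_{I'}=-\tfrac\ve4(27\ell_1+67\ell_2).
\end{equation}
For the model lines this gives $\ell=\la$. Since $\ell$ involves only the inputs, it is $C^1$, with
\begin{equation}\label{ell2}
\nabla(\ell-\la)=O(\ve),\qquad\ell(0)=O(\dl_1/\ve).
\end{equation}
The set $\{\ell=0\}$ is where the four inputs collide.

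\begin{lemma}\label{slice}
If $\ell_1,\ell_2\ge0$, or if $\La_1,\La_2\ge0$, then the $m_b$ differ by $O(\ve^2|\ell|)$ from those of the model lines with $\la=\ell$, and $\La_i=\ve\ell_i+O(\ve^2|\ell|)$. In any slice, $\La_1\ge0$ implies $m_I\ge0$, and $\La_2\ge0$ implies $m_{I'}\le0$.
\end{lemma}

\begin{proof}
If the curve $o$ passes through $a\cap b$, then \eqref{graph} gives $m_o=\theta m_a+(1-\theta)m_b+O(\ve)(|m_a|+|m_b|)$. So the numbers $m_b$ satisfy \eqref{net}, with weighted means for $\E$, up to errors $O(\ve\max|m_b|)$. That finite system is a contraction. Hence $m_b=O(\ve|\ell|)$, and the $m_b$ are within $O(\ve^2|\ell|)$ of its exact solution. If $\ell_1,\ell_2\ge0$, the exact solution is given by the model lines. If $\La_1,\La_2\ge0$, only the first entries of the minimum and maximum occur, and the model lines solve this linear system for every $\ell$. In both cases the formula for $\La_i$ follows.

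If $\La_1\ge0$, then $G_J\le G_I$ and $G_J\le G_{J'}$ at $x=X$. So $J\cap J'$ is not to the left of $V$, and $m_I\ge0$. The last claim is symmetric.
\end{proof}

We now fill in the states. For $|k|\le k_0$ define two functions $u_k^\pm$ slice by slice. For $x>X$ put $u_k^\pm=\pm5$. For $x<X$, going upward, both functions equal $u_{-4}$ below $\Gamma_1$, then $u_{-3}$ up to $\Gamma_2$, then $u_{-2}$ up to $\Gamma_3$. Symmetrically, they equal $u_2,u_3,u_4$ above $\Gamma_3'$. Between $\Gamma_3$ and $\Gamma_3'$ we use the front of type $R_k$ issuing from $V$, which we also call $R_k$. Its trace is $\max_{a\in\{C,J\}}\min_{b\in\{C',J'\}}\E_{R_k}(\vp_a,\vp_b)$. In this region:
\begin{itemize}
\item $u_k^+$ equals $u_{-1}$ below the line $y=Y+(x-X)$, then $k$ up to $R_k$, and $u_1$ above $R_k$;
\item $u_k^-$ equals $u_{-1}$ below $R_k$, then $k$ up to the line $y=Y-(x-X)$, and $u_1$ above that line.
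\end{itemize}

Recall that $U$ is an entropy \emph{subsolution} if $\dv[\mathbf 1_{U>v}(\Phi(U)-\Phi(v))]\le0$ for all constants $v$, and a \emph{supersolution} if $\dv[\mathbf 1_{U<v}(\Phi(v)-\Phi(U))]\le0$ for all $v$. Kruzhkov's doubling of variables \cite{Kr} gives the comparison principle for bounded functions continuous in time with values in $L^1_{loc}$: a subsolution which lies below a supersolution on the base of a cone of dependence lies below it in the whole cone.

\begin{lemma}\label{entropy}
In $\B$, $u_k^+$ is a supersolution and $u_k^-$ is a subsolution. The shocks of the ten types satisfy the strict Lax inequalities.
\end{lemma}

\begin{proof}
Both functions are classical solutions between finitely many Lipschitz surfaces, so only the jumps need to be checked. Let $v_-<v_+$ be the values at a jump, and let $\nu$ be the normal pointing to the side of $v_+$. The supersolution condition is $\nu\cdot(\Phi(v)-\Phi(v_-))\ge0$ on $[v_-,v_+]$. The subsolution condition is $\nu\cdot(\Phi(v)-\Phi(v_+))\ge0$ on $[v_-,v_+]$.

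On a shock of type $b$ take $\nu=(-\p_xG_b,1,-\nabla_ZG_b)$. The function $P(v)=\nu\cdot(\Phi(v)-\Phi(v_-))$ vanishes at $v_\pm$ and is $O(\ve)$-close to $P_b$ in $C^2$. By Lemma \ref{flux}(b) it is convex near an end state $\pm2$, and it suffices to check the sign of $P'$ at that end. Let $e=(-1,-\frac12)$. By Lemma \ref{flux}(a),(e) and \eqref{graph},
$$P'(u_{-2})=-2\p_e\vp_b+O(\ve^3).$$
By \eqref{pb}, $p_A(e)=-1$ and $p_B(e)=p_C(e)=1$. Lemma \ref{exist} therefore gives $P'(u_{-2})>0$ on $A$, where $u_{-2}=v_-$, and $P'(u_{-2})<0$ on $B$ and $C$, where $u_{-2}=v_+$. These are the required signs. For the upper shocks use $e=(-\frac12,-1)$, for which $p_{A'}(e)=1$ and $p_{B'}(e)=p_{C'}(e)=-1$.

On $R_k$, the function $\nu\cdot(\Phi(v)-\Phi(k))$ has a double zero at $k$ and is $O(k_0+\ve)$-close to $g-g(0)$ in $C^2$. By Lemma \ref{flux}(d) it is nonnegative on $[u_{-1},u_1]$ if $k_0$ is small. On the line $y=Y+(x-X)$ we have $\nu=(-1,1,O(\ve))$. The condition follows from the last part of (d) and from $(g-f)'(-1)>0$. The other line is symmetric. Finally, the states adjacent to $x=X$ from the left are among $u_{\pm3},u_{\pm4}$, and there the condition follows from (c).
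\end{proof}

\section{Behavior of the shock surfaces near the collision}

Suppose $\La_1(Z)\ge0$. Starting from the point $V$ of the slice $Z$, follow $E_C$ to the edge $B\cap I$, then $E_B$ to the edge $A\cap J$, then $E_A$ to the edge $V_1$. By \eqref{tri} and the Lipschitz bounds, the changes in $x$ are $(-1,-1,2)\La_1(Z)$ up to factors $1+O(\ve)$. Along the way $\La_1$ changes only by such a factor. So the path ends at the point $V$ of a slice $T_1Z$ with $\La_1(T_1Z)\ge0$. Define $T_2$ on $\{\La_2\ge0\}$ in the same way, using the upper triangle. By \eqref{sig},
\begin{equation}\label{T}
T_iZ=Z-\tfrac23\La_i(Z)\,(w_i+O(\ve)),\qquad\La_i(T_iZ)=(1+O(\ve))\La_i(Z).
\end{equation}

We first show that the pattern near the origin depends only on the data near the origin.

\begin{lemma}\label{local}
There is $M$ such that the following holds for small $r$. Suppose that two sets of data of size $\dl_1\le\ve r$ have the same flux, the same $u_i$ in the ball of radius $Mr$ about the origin, and the same input traces for $|\zeta|\le Mr$. Then they have the same point $V$ and the same triangles in every slice $|Z|\le r$.
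\end{lemma}

\begin{proof}
Let $\mathcal T$ be the set of all points reached from $\{|Z|\le2r\}$ by applying the maps $T_1,T_2$ of the first data, where they are defined. The form $67\la_1+27\la_2$ is positive on both $w_1$ and $w_2$. So by \eqref{ell}, \eqref{ell2} and \eqref{T}, each step decreases $m_I/\ve$ by at least $c$ times its length. After a $T_1$-step we have $m_I\ge0$ by Lemma \ref{slice}. Hence, in any finite sequence of steps, the total length up to the last $T_1$-step is $O(r)$. Each later step is a $T_2$-step. It decreases $-m_{I'}/\ve$ by at least $c$ times its length and leaves it nonnegative. Thus $|Z|=O(r)$ on $\mathcal T$. For large $M$, all points and trajectories used below lie where the two sets of data agree.

Mark the objects of the second data by a tilde. Let $\Delta$ be the supremum, over $Z\in\mathcal T$, of $|\tilde G_C-G_C|(X,Z)$ where $\La_1\ge0$ and of $|\tilde G_{C'}-G_{C'}|(X,Z)$ where $\La_2\ge0$. By \eqref{clip}, $\tilde V$ is the crossing of $\max\{G_J,\min(\tilde G_C,G_I)\}$ with its mirror analogue. Whatever the signs of the $\La_i$, these two functions are within $\Delta$ of $Y$ at $x=X$. Their slopes are at least $4-O(\ve)$ and at most $-4+O(\ve)$. Hence
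$$|\tilde Y-Y|\le\Delta,\qquad|\tilde X-X|\le(\tfrac14+O(\ve))\Delta .$$

Suppose $\La_1(Z)\ge0$. The point $\tilde V_1$ lies on $\tilde C$, neither to the left of $\tilde V$ nor above it. So its abscissa is also within $(\frac14+O(\ve))\Delta$ of $X$. Since $\tilde A$ passes through $\tilde V_1$, we get $|\tilde G_A-G_A|(X,Z)\le(\frac32+O(\ve))\Delta$. Use this at $T_1Z$ and apply Lemma \ref{edge}(2) twice, and argue likewise for the upper triangle. This gives $\Delta\le(\frac14+O(\ve))\Delta$. So $\Delta=0$ and $\tilde V=V$ on $\mathcal T$. The triangles in the slices $|Z|\le r$ are generated by the inputs and by trajectories from $V$ over $|Z|\le2r$, so they agree as well.
\end{proof}

Let $S=\{\La_2>0\}$. The value of $\vp_b$ ``at $V(Z)$'' will refer to the point $Z_b(V(Z),Z)$. Call $Z\in S$ a \emph{corner point} if $\vp_{C'}$ has a corner at $V(Z)$, or if $\La_1(Z)\ge0$ and $\vp_C$ has a corner at $V(Z)$.

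\begin{lemma}\label{corner}
Let $Z\in S$.

\noindent(1) $T_2Z\in S$, and $T_1Z\in S$ when it is defined.

\noindent(2) $\vp_{C'}$ has a subgradient at $V(Z)$. So does $\vp_C$ if $\La_1(Z)\ge0$.

\noindent(3) If $T_1Z$ or $T_2Z$ is a corner point, or if $\La_1(T_2Z)=0$, then $Z$ is a corner point.
\end{lemma}

\begin{proof}
(1) For $T_2$ this follows from \eqref{T}. Let $e=(-\frac12,1)$, a positive multiple of $-w_1$. On $S$, $X$ is the smaller of the abscissas of $C'\cap C$ and $C'\cap J$. For the model lines these are $\ve X^0$ and $\ve(X^0+\frac6{13}\la_1)$. By Lemma \ref{exist},
$$|\ve^{-1}\p_eX-X^0(e)|\le\tfrac1{13}(3+\tfrac15)+O(\ve)<\tfrac14 .$$
Therefore $6\p_e\La_2\ge\ve(6-\frac15-\frac54)-O(\ve^2)\ge3\ve$ almost everywhere on $S$. With \eqref{T} this gives $\La_2(T_1Z)\ge\La_2(Z)$.

(2) Let $D$ be the supremum over $S$ of the values of $\df$ in question; it is finite. At $V(T_1Z)$ the front $J'$ lies strictly above $V$, by (1). So $\vp_A=\E_A(\vp_C,\vp_{C'})$ nearby. At $V(T_2Z)$, the function $\vp_{A'}$ is touched from below by $\E_{A'}(\vp_{C'},\vp_C)$ if $\La_1(T_2Z)\ge0$, and by $\E_{A'}(\vp_{C'},\vp_J)$ if $\La_1(T_2Z)\le0$. The inputs are $C^1$, so Lemma \ref{edge}(3) gives $D\le(\frac16+O(\ve))D$. Thus $D=0$.

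(3) If $T_iZ$ is a corner point, the same relations, together with (2) and Lemma \ref{edge}(3), give a corner of $\vp_A$ or $\vp_{A'}$ at $V(T_iZ)$. Two more applications of Lemma \ref{edge}(3) carry it to $\vp_C$ or $\vp_{C'}$ at $V(Z)$.

If $\La_1(T_2Z)=0$, both entries of the maximum touch $\vp_{A'}$ from below at $V(T_2Z)$, and each supplies a subgradient. Evaluate these on $e=(1,0)$ and divide by $\ve$. By Lemmas \ref{edge}(3) and \ref{exist}, the results are within $\frac15+O(\ve)$ of $p_{A'}(e)$ and of $p_{A'}(e)-\frac{12}{13}$ respectively. They are different, so $\vp_{A'}$ has a corner, and we conclude as before.
\end{proof}

Where $\ell_2>0$ put $\rho=\ell_2$ and $\omega=\ell_1/\ell_2-4$, so that $\omega=0$ is the direction of $w_2$. Let $S_j$ be the sector $\{\rho>0,\ |\omega|\le j\}$. By Lemma \ref{slice}, $\La_1,\La_2>0$ on $S_3$. Wherever $\La_1,\La_2\ge0$, Lemma \ref{slice}, \eqref{ell2} and \eqref{T} give
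\begin{equation}\label{step}
\ell(T_iZ)=\ell-\tfrac23\ve\ell_iw_i+O(\ve^2|\ell|).
\end{equation}

\begin{lemma}\label{lin}
Let $T_i^0Z=Z-\frac23\ve\la_iw_i$. On $S_1$, the map $T_i-T_i^0$ has local Lipschitz constant $O(\ve^2)$.
\end{lemma}

\begin{proof}
Let $\vartheta(Z)$ be the larger of the local Lipschitz constants of $\vp_C-\ve p_C$ and $\vp_{C'}-\ve p_{C'}$ at $V(Z)$. Always $\vartheta=O(\ve)$. Over $S_3$ the minimum and maximum in \eqref{net} are attained only by their first entries. So, if $Z$, $T_1Z$ and $T_2Z$ lie in $S_3$, Lemma \ref{edge}(1) gives
$$\vartheta(Z)\le\tfrac16\max\{\vartheta(T_1Z),\vartheta(T_2Z)\}+O(\ve^2).$$
One step changes $\omega$ by $O(\ve)$. Starting from $S_2$ we may thus iterate $c/\ve$ times, which gives $\vartheta=O(\ve^2)$ on $S_2$. For $Z\in S_1$, the same bound then holds for all traces along the path defining $T_iZ$. Hence the abscissas of the edges on this path differ from the model ones, $\ve X^0$, $\ve(X^0-\la_i)$ and $\ve(X^0-2\la_i)$, by functions with local Lipschitz constant $O(\ve^2)$. Since $Z_b$ is constant on each leg of the path, \eqref{sig} gives the claim.
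\end{proof}

\begin{lemma}\label{dense}
If $\omega_0$ is small, the corner points are dense in $\{\rho>0,\ \omega_0<\omega<2\omega_0\}$.
\end{lemma}

\begin{proof}
Let $\mathcal O$ be a nonempty open subset of this sector. By Lemma \ref{corner}(3), it is enough to find a point of $\mathcal O$ and a sequence of steps, ending with $T_2$, which takes it to $\{\La_1=0\}$.

Use the coordinates $\la_2$ and $\xi=(\la_1-4\la_2,z'')$, in which $T_2^0(\la_2,\xi)=((1-\frac23\ve)\la_2,\xi)$. A \emph{disc} of radius $R$ with center $Z_0$ is a graph $\la_2=\gamma(\xi)$ through $Z_0$, over the ball $|\xi-\xi(Z_0)|\le R$, with $\operatorname{Lip}\gamma\le1$. The set $\mathcal O$ contains a disc.

Given a center with $\omega_0<\omega<3\omega_0$, perform the following cycle. First apply $T_1$ until the center has $\omega\le\omega_0$. By \eqref{step} each step lowers $\omega$ by an amount comparable to $\ve$, so this takes $O(\omega_0/\ve)$ steps. Then apply $T_2^n$, where $(1-\frac23\ve)^n=\frac12+O(\ve)$. By \eqref{step}, the new center has $\omega=2\omega_0+O(\ve)$, and its $\rho$ has been multiplied by $\frac12+O(\omega_0)$.

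There is a small $c_1>0$, independent of $\omega_0$ and $\ve$, such that a ball containing all discs of radius $c_1\rho$ about the center stays in $S_1$ during the cycle. By Lemma \ref{lin}, on this ball the cycle differs from $(\la_2,\xi)\mapsto(\la_2/2,\xi)$ by a map with Lipschitz constant $O(\omega_0)$. So the image of a disc of radius $R\le c_1\rho$ contains a disc of radius $\frac9{10}R$ about the new center. The ratio $R/\rho$ thus grows by at least $\frac32$ in each cycle. After finitely many cycles we obtain a disc $\mathcal D$ with $R=c_1\rho$, every point of which is reached from $\mathcal O$. Its center has $\omega>0$. If $\omega_0$ is small compared with $c_1$, it also contains a point with $\omega\le-c_1/2$.

Now apply $T_2$ repeatedly to $\mathcal D$. As long as $\La_1>0$ on the image, \eqref{step} applies. Choose $n_1=O(1/\ve)$ with $(1-\frac23\ve)^{n_1}=c_1/10+O(\ve)$. If $\La_1$ stayed positive for $n_1$ steps, the second point would reach $\omega\le-5+O(\ve)$. Then $\ell_1\le-c|\ell|$ there, which contradicts Lemma \ref{slice}. So there is a first $j\le n_1$ such that $\La_1\le0$ somewhere on $T_2^j\mathcal D$. After $j-1$ steps the image of the center has $\ell_1\ge c|\ell|$, hence $\La_1\ge c\ve|\ell|$. One more step changes $\La_1$ by only $O(\ve^2|\ell|)$, so it stays positive there. Since $T_2^j\mathcal D$ is connected, $\La_1$ vanishes at one of its points.
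\end{proof}

\section{Formation of the pattern and proof of Theorem 1.1}

Fix $\ve$ as above. We shall choose further small parameters in the order $r_1,\eta,\kappa,r,\dl$, each small in terms of the previous ones. The symbol $o(1)$ refers to $\dl\to0$. It is convenient to pose the initial data at a time $t_0=-1-O(r)$, and to translate time at the end.

\begin{proof}[\bf Proof of Theorem \ref{main}]
\emph{Step 1. The initial datum.}
The \emph{reference data} are $F=F^0$, $u_i=i$ and $\vp_b=\ve p_b$ for the inputs. Denote the corresponding functions of Lemma \ref{entropy} by $U_k^\pm$. Define $\bar U$ as follows. It equals $0$ for $x>X$. For $x<X$ it equals $k$ on $R_k$ for $|k|\le k_0$, it equals $-1$ between $\Gamma_3$ and $R_{-k_0}$, and it equals $1$ between $R_{k_0}$ and $\Gamma_3'$. Elsewhere it equals the common value of the $U_k^\pm$. (The fronts $R_k$ are ordered and fill a wedge; see Step 4.) Then $U_k^-\le\bar U\le U_k^+$ for all $|k|\le k_0$.

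We mark some points of the hyperplane $t=-1$. The \emph{foot of the state} $i$ is $-(\Phi^0)'(i)$. The \emph{foot of the input} $b$ is $-(\Phi^0(j_b)-\Phi^0(i_b))/(j_b-i_b)$. The characteristics and input trajectories through the origin start from these points. Let $K$ consist of all the feet, together with the segments joining the foot of each input to the feet of its two states.

Up to $O(\ve)$, in $\B\cap\{x<0\}$ the states $-4,-3,-1$ of both $U_k^\pm$ occupy at least the sectors $y<13x$, $13x<y<4x$ and $4x<y<x$. By Lemma \ref{flux} the feet of these states lie strictly inside these sectors. The feet of $I$ and $J$ have $(x,y)=(-12,-156)$ and $(-4,-16)$. The foot of the state $-2$ is the point $(x,y)=(0,0)$ of the slice $Z=(2,1)$. It equals $\ve(X^0,Y^0)+\ve\la_1(-1,-8)$, so by Lemma \ref{slice} it lies inside the lower triangle. Likewise the foot of the state $2$ lies inside the upper triangle of the slice $Z=\frac15(1,2)$, and the other upper feet are symmetric.

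Hence there are neighborhoods $\N'\Subset\N$ of $K$ in $\{t=-1\}$ such that, near each point of $\overline\N$, the functions $\bar U$ and $U_k^\pm$ coincide and are either constant or a single planar input shock.

For each input apply Lemma \ref{form} of the Appendix, with $y-s_bx-\ve p_b(Z-\sigma_bx)$ as the normal coordinate. The normal flux is $P_b+O(\ve)$ up to a constant, so it is strictly concave. After scaling by $r$, we get a smooth planar profile at a common time $t_0=-1-O(r)$ which has become exactly the reference shock at $t=-1$. Mollify $\bar U(-1,\cdot)$ at scale $r$, replace it by these profiles near $\overline\N$ by means of a partition of unity, and cut it off outside $\B$. This is $u_0^0$.

Let $F,u_0$ satisfy \eqref{open}. By finite speed of propagation we may assume that $u_0-u_0^0$ is supported in a fixed ball. The local maximum principle gives
\begin{equation}\label{rough}
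\inf_{B(P,O(r))}\bar U-O(\dl)\ \le\ u(P)\ \le\ \sup_{B(P,O(r))}\bar U+O(\dl),\qquad P\in\B\cap\{t=-1\}.
\end{equation}

\emph{Step 2. Three sets of data.}
Let $u_i$ be the classical solution equal to $i+u_0-u_0^0$ at time $t_0$. It exists on $2\B$ and is $o(1)$-close to $i$ in $C^1$. By Lemma \ref{form} and finite speed of propagation, near $\overline\N$ the function $u(-1,\cdot)$ consists of the $u_i$, separated by surfaces which are $o(1)$-close in $C^1$ to the reference inputs. Flow these surfaces along $E_b$ to $x=0$, and extend the resulting traces to functions $\vp_b=\ve p_b+o(1)$ in $C^1(\R^{d-1})$. We call these the \emph{central data}.

Choose a smooth $\chi$ with $0\le\chi\le1$, $\chi=0$ near $K$ and $\chi=1$ outside $\N'$. Let $u_i^\pm$ be the classical solution equal to $u_i\pm\kappa\chi$ at $t=-1$. Consider the segment from the foot of an input to the origin. The reference characteristics of the two adjacent states through this segment start in $K$. So we can fix $r_1$ such that the following hold for all small $\kappa$ and $\dl$.
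\begin{itemize}
\item[(i)] $u_i^\pm=u_i$ in the ball of radius $r_1$ about the origin.
\item[(ii)] For each input, the trajectories with $|Z_b|+|y_b|\le4r_1$ meet $t=-1$ inside $\N'$, and $E_b^\pm=E_b$ along them between $t=-1$ and $x=0$.
\end{itemize}
Choose a smooth $\chi_0$ with $0\le\chi_0\le1$, $\chi_0=0$ for $|\zeta|\le r_1/2$ and $\chi_0=1$ for $|\zeta|\ge r_1$. For the inputs put
$$\vp_b^\pm=\vp_b+\eta\big(\mp1+\tfrac{s_b}{20}\big)\chi_0 .$$
Where $\chi_0=1$, this is the change of trace caused by the translation $\tau^\pm=\eta(-\frac1{20},\mp1)$ of the $(x,y)$-plane. From now on $\overline u_k$ is the supersolution of Lemma \ref{entropy} for the data $(F,u_i^+,\vp_b^+)$, and $\underline u_k$ is the subsolution for the data $(F,u_i^-,\vp_b^-)$.

\emph{Step 3. Comparison.}
We claim that, for $|k|\le k_0/2$,
\begin{equation}\label{sand}
\underline u_k\le u\le\overline u_k
\end{equation}
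on $\B\cap\{t=-1\}$. We prove the upper bound; the lower one is symmetric.

First compare the $+$ data with the reference data translated by $\tau^+$. Their input traces differ by $O(\varpi)$, where $\varpi(\zeta)=\kappa+\eta r_1/(r_1+|\zeta|)$. The change of the fields changes each $\E_o$ by $O(\kappa)$. By Lemma \ref{edge}(1), composition with $\alpha$ or $\beta$ changes $\varpi$ by a factor $1+O(\ve)$. Iterating the contraction of Lemma \ref{exist}, we find that all traces differ by $O(\varpi)$. The constant does not depend on $r_1$, $\eta$ or $\kappa$. In particular all fronts of $\overline u_k$ are within $O(\eta)$ of the reference fronts.

In $\N$, therefore, $\overline u_k$ has only input fronts, and $u_i^+\ge u_i$. These fronts lie on or below the shocks of $u$. Where $|Z_b|\le2r_1$, this follows from (ii) and $\vp_b^+\le\vp_b$. Elsewhere $\vp_b^+\le\vp_b-\eta/3$, while $y_b$ and $Z_b$ change only by $O(\kappa)$. So $u\le\overline u_k$ in $\N$.

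Outside $\N'$ the input fronts have $|Z_b|\ge r_1$. The other fronts at $t=-1$ are determined by the edge $V$ at times $t\le-1$ and by the triangles, and these involve the traces only where $|\zeta|\ge c$. So outside $\N'$ the fronts of $\overline u_k$ are within $O(\kappa+\eta r_1)$ of those of $U^+_{k-\kappa}$ translated by $\tau^+$. This translation moves every front, including $x=X$, by at least $c\eta$ toward the side of its smaller value. Moreover each value of $\overline u_k$ exceeds the corresponding value of $\min(U^+_{k-\kappa},4)$ by at least $\kappa/2$, and $\bar U\le\min(U^+_{k-\kappa},4)$. If $r_1$ is small and $r\ll\kappa\ll\eta$, $\dl\ll\kappa$, then \eqref{rough} gives $u\le\overline u_k$ outside $\N$.

By Lemma \ref{entropy} and the comparison principle, \eqref{sand} holds almost everywhere in each cone of dependence contained in $\B\cap\{t\ge-1\}$.

\emph{Step 4. Conclusion.}
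By (i) and Lemma \ref{local} there is a small $r_0>0$, depending only on $r_1$, such that the three sets of data have the same $V$ and the same triangles for $|Z|\le r_0$. For the central data, the open set
$$\mathcal Z=\{|Z|<r_0/2,\ \rho>0,\ \omega_0<\omega<2\omega_0\}$$
is nonempty by \eqref{ell2}. Its corner points are dense by Lemma \ref{dense}. Put
$$\Omega=\{(V(Z),Z)+\tau\Phi'(k):\ Z\in\mathcal Z,\ 0<\tau<T,\ |k|<k_0/2\}.$$

By Lemma \ref{flux}(d), for $\tau>0$ and $|k|\le k_0$ the $(x,y)$-part $q$ of $\tau\Phi'(k)$ ranges over a convex sector and determines $(\tau,k)$ smoothly. The $Z$-part is a Lipschitz function $\Theta(q)$. Since $\operatorname{Lip}V=O(\ve)$, the map $(Z,q)\mapsto(V(Z)+q,Z+\Theta(q))$ is bi-Lipschitz. So the fronts $R_k$ are disjoint in $x<X$, and by their slopes they rise with $k$. Also $\Omega$ is open, and $(Z,\tau,k)$ are locally bi-Lipschitz coordinates on it. In $\Omega$, \eqref{sand} says that $u\le k$ just below $R_k$ and $u\ge k$ just above it. Using this for all rational $k$, we see that $u$ equals the coordinate $k$ almost everywhere in $\Omega$. In particular $u$ is locally Lipschitz there.

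Let $Z\in\mathcal Z$ be a corner point. Near $Z$ we have $V=C\cap C'$. By Lemmas \ref{corner}(2) and \ref{edge}(3), the traces of $A$ and of every $R_k$ have a corner at $V(Z)$. So $R_k$ has no tangent hyperplane at any point of its ray from $V(Z)$. If $u$ were differentiable at such a point, its gradient would be nonzero, because $k$ is a bi-Lipschitz coordinate. The level set $R_k$ would then have a tangent hyperplane, a contradiction. Since $u$ is Lipschitz and constant on the rays, whose direction is a smooth function of $u$, differentiability of $u(t,\cdot)$ at a point implies that of $u$. So $u(t,\cdot)$ is not differentiable there either. These rays are dense in every section of $\Omega$. After the translation of time by $-t_0=1+O(r)$, this proves (1).

For (2), let $\Sigma$ be the union of the open arcs of trajectories of $E_A$ from $V(Z)$, $Z\in\mathcal Z$, to the edge $A\cap J$. By \eqref{sand}, $u=u_{-2}$ just below $\Sigma$ and $u=u_{-1}$ just above it. The Lax inequalities are strict by Lemma \ref{entropy}. The arcs issuing from corner points are dense in $\Sigma$, and $\Sigma$ has no tangent hyperplane along them.
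\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
Let $d+1\ge\deg h$. Complete $f,g,h$ to a basis of the polynomials of degree at most $d+1$ modulo affine functions. Multiply the added polynomials by a small constant, so that the resulting flux is within $\dl/2$ of $F^0$. The components of the Burgers flux form another basis of the same space. Hence the two equations differ by a linear change of $\mathbf x$ and a Galilean transformation, which preserve (1) and (2).
\end{proof}

\section{Appendix}

Here we follow one nearly planar shock from its birth until it has absorbed the initial transition layer. Near the blowup set this is a version of the construction in \cite{YZ}. Since we need every dimension, and continuous dependence on flux and data, we give a proof. It uses the following standard theorem \cite[Theorem 4.1]{HPS}: a compact normally hyperbolic invariant manifold of a $C^1$ flow has a $C^1$ local unstable manifold, and both persist and vary continuously in $C^1$ under $C^1$-small changes of the flow.

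In this section the space variables are $(x',y)\in\R^{d-1}\times\R$, and $g$ is the $y$-component of a smooth flux $F^0$.

\begin{lemma}\label{form}
Let $v_-<v_+$, $g(v_-)=g(v_+)$ and $g''<0$ on $[v_-,v_+]$. There is a smooth nondecreasing function $W(y)$, equal to $v_\pm$ near $\pm\infty$, such that the following holds for every large fixed $t_1$. Let $F-F^0$ and $\psi$ be smooth and small in $C^N$, with $N$ large and $\psi$ supported in a fixed ball. Then at time $t_1$ the entropy solution with datum $W+\psi$ agrees, below and above a graph $y=G(x')$, with the classical solutions with data $v_-+\psi$ and $v_++\psi$. Moreover $\|G\|_{C^1}\to0$ as the perturbation tends to zero.
\end{lemma}

\begin{proof}
Choose $W$ so that $q=g'\circ W$ is constant on each side of $[-1,1]$, $q''<0$ on $(-1,0)$, $q''>0$ on $(0,1)$ and $q'''(0)>0$. By the equal area rule, the unperturbed solution has exactly one shock, born at $t^*=-1/q'(0)$. For $t>t^*$, the feet $\xi^-<\xi^+$ of the two characteristics entering it satisfy $1+tq'(\xi^\pm)>0$. For large $t$ they lie outside $[-1,1]$, and the shock is stationary. At the end we translate $W$ so that it rests at $y=0$.

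For the perturbed problem we may take $x'$ in a large torus. Write $X=(t,x')$. By the implicit function theorem, the characteristics starting at height $\xi$ sweep out a graph $y=Y(X,\xi)$ and carry a value $U(X,\xi)$. These smooth functions are close to $\xi+tq(\xi)$ and $W(\xi)$.

A shock is given by two functions $\xi^\pm(X)$ with $Y(X,\xi^+)=Y(X,\xi^-)$. Let $(\sigma,\sigma_y)$ be the difference quotient of $(u,F(u))$ between the two values of $U$. Along $\dot X=\sigma$, the Rankine--Hugoniot condition reads
\begin{equation}\label{rh}
Y_\xi(X,\xi^\pm)\,\dot\xi^\pm=\sigma_y-\sigma\cdot\nabla_XY(X,\xi^\pm).
\end{equation}
Put $\xi^\pm=m\pm s$ and $w=s^2$, and let $D=(Y(X,\xi^+)-Y(X,\xi^-))/2s$. The right side of \eqref{rh} vanishes at $s=0$, so it equals $\mp2sK(\pm s)$ for a smooth function $K$ of $(X,m,s)$. Near the blowup set, $K$ is close to $q'(0)/2<0$. Similarly $Y_\xi(X,\xi^\pm)=D\pm sL(\pm s)$, where
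$$L(s)=j+\tfrac13sY_{\xi\xi\xi}(X,m)+O(s^2),\qquad j=Y_{\xi\xi}(X,m).$$
On $\{D=0\}$, after multiplication by $-L(s)L(-s)$, the equations become
$$X'=-L(s)L(-s)\sigma,\quad m'=K(s)L(-s)+K(-s)L(s),\quad w'=2s\big[K(s)L(-s)-K(-s)L(s)\big].$$
The right sides and $D$ are even in $s$, hence smooth in $w$, and we extend them to $w<0$. Since $\p_tD<0$, we can use $(x',m,w)$ as coordinates on $\{D=0\}$.

The blowup set $\{w=j=0\}$ is a torus of equilibria, on which $t=T^*(x')$. To first order at this torus,
$$w'=-\tfrac43KY_{\xi\xi\xi}\,w,\qquad j'=2KY_{\xi\xi\xi}\,j+O(w).$$
As $KY_{\xi\xi\xi}<0$, the torus is normally hyperbolic. Its unstable manifold is a $C^1$ graph $m=m(x',w)$, which depends continuously on the perturbation. On this graph $j=O(w)$, and $\p t/\p w>0$ because $\p_wD>0$. So its part $w>0$ defines $\xi^\pm(X)$ for small $t-T^*(x')>0$. These functions satisfy \eqref{rh}, and $Y_\xi(X,\xi^\pm)=\frac13wY_{\xi\xi\xi}+O(s^3)>0$. In the unperturbed case they give the one-dimensional shock, since that is a trajectory issuing from the torus.

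At later times $Y_\xi(X,\xi^\pm)$ is bounded below along the unperturbed shock. Near it, $\xi^\pm$ are therefore smooth functions of $(X,y)$. We continue the perturbed shock by the flow of the smooth field $(\sigma,\sigma_y)$, and it stays $C^1$-close to the unperturbed one up to time $t_1$.

Define $u=U$ at the points $y=Y$, discarding the labels $\xi\in(\xi^-,\xi^+)$. For the remaining labels, $Y_\xi>0$ off the blowup set. Near that set this holds because $Y_\xi$ is convex in $\xi$, and elsewhere by continuity. So $u$ is well defined, and it is classical off the closure of the shock. The $x'$-gradient of the shock is small, so the normal flux is concave and the upward jump is admissible. Hence $u$ is the entropy solution. At time $t_1$ only labels $|\xi|>1$ remain, which gives the stated form.
\end{proof}

\end{document}
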